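# The Optimal Loss in the Quadratic Large Sieve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B(M,N)$ be the best constant in the large sieve inequality for Jacobi symbols of odd squarefree $m\le M$ and $n\le N$. We prove that $B(M,N)\ll (M+N)\sqrt{\log 2MN}$, and that the square root of the logarithm cannot be replaced by anything of smaller order. We also find the optimal loss as a function of the ratio $M/N$. The proofs embed the Jacobi symbols in a larger matrix, built from vertex operators for $U_q(\widehat{\mathfrak{sl}}_2)$, whose functional equation is an exchange relation of fermionic type.

## 1. Introduction

### 1.1 Motivations

The aim of this paper is to measure how far Jacobi symbols are from orthogonal. Let $B(M,N)$ be the least number such that
$$\sideset{}{^*}\sum_{m\le M}\Big|\sideset{}{^*}\sum_{n\le N}a_n\Big(\frac nm\Big)\Big|^2\le B(M,N)\sideset{}{^*}\sum_{n\le N}|a_n|^2$$
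for all complex $a_n$. The stars restrict to odd squarefree integers. By reciprocity and duality, inverting the symbol or interchanging $M$ and $N$ changes $B$ by a bounded factor.

Heath-Brown [HB] proved that $B(M,N)\ll_\varepsilon (MN)^\varepsilon(M+N)$. Liu [L] made the dependence on $\varepsilon$ explicit and raised the possibility of a logarithmic loss. The recent preprint [D] removes the loss on dyadic intervals, and deduces that a single logarithm suffices on initial intervals. We know [D] only through these announced results, and nothing below depends on it.

For cubic and quartic characters, orthogonality fails by a power, because Gauss sums are biased [DR, FDH]. Quadratic characters have no such bias, so one might expect $B(M,N)\ll M+N$. We show that this is false, and we find the correct loss.

### 1.2 Methods and Main Results

**Theorem 1.1.** *The following hold with absolute implied constants.*

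*(a) For all $M,N\ge1$,*
$$B(M,N)\ll (M+N)\,\frac{\log 2MN}{\sqrt{\log 2MN}+|\log(M/N)|}.$$

*(b) For all $L\ge1$ and $0\le\Delta\le L$, there exist $M\le e^L$ and $1\le N\le Me^{-\Delta}$ with*
$$B(M,N)\gg M\,\frac{L}{\sqrt L+\Delta}.$$

In particular,
$$0<\limsup_{N\to\infty}\frac{B(N,N)}{N\sqrt{\log N}}<\infty .$$
Moreover, $B(M,N)\ll M/\theta$ whenever $N\le M^{1-\theta}$, and this dependence on $\theta$ is optimal.

The following picture explains the answer. Call $\log(m/n)$ the *step* of a matrix entry, and cut the matrix into bands according to step. Poisson summation interchanges two consecutive steps and produces a minus sign. The bands therefore behave like creation operators for fermions, and $B(M,N)/M$ behaves like a maximal number of particles. The particles need distinct steps, each at least $\Delta$, with sum at most $L$. There is room for about $L/(\sqrt L+\Delta)$ of them.

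To prove this, we must iterate Poisson summation about $\sqrt L$ times without losing a constant factor each time. So we replace the Jacobi symbols by twisted multiplicative weights with an exact functional equation. This device comes from the theory of multiple Dirichlet series. Proposition 2.1(ii) and the proof of Proposition 2.2 follow the pattern of [CG] and [W, §2.2]. Our weights have several states for each prime power, and they are matrix elements of vertex operators.

A link between metaplectic Whittaker functions and quantum Fock spaces appears in [BBBG]. Proposition 2.3 is a form of Sweet's formula for the metaplectic gamma factor. Our exchange relation is of Zamolodchikov–Faddeev type [ZZ]. The iteration in Section 4 combines Heath-Brown's recursion with an estimate familiar from deformed commutation relations [BS].

### 1.3 Further Directions

Part (b) shows that (a) is the best uniform bound. It gives $B(M,M)\asymp M\sqrt{\log M}$ for some $M$ in every interval $[e^{cL},e^L]$, with $c>0$ absolute. We expect this for every large $M$, but we do not prove it. It would also be interesting to know whether $B(N,N)/(N\sqrt{\log N})$ has a limit.

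### 1.4 Background and Notation: Vertex Operators

Fix $-1<q<0$ and put $(y)_\infty=\prod_{j\ge0}(1-yq^{4j})$. Let $e_i,f_i,t_i$ $(i=0,1)$ generate $U_q(\widehat{\mathfrak{sl}}_2)$ over $\mathbb R$. Let $V(\Lambda_i)$ be the two integrable level one modules, with highest weight vectors $|i\rangle$. We grade them by the number of $f$'s applied. Facts (V1)–(V4) are in [DFJMN, JM]; see also [JKKKM, Appendix A].

**(V1)** There are unique maps $\Phi_\pm(\zeta)$ from each $V(\Lambda_i)$ to the completion of $V(\Lambda_{1-i})$, with $\langle1|\Phi_-|0\rangle=\langle0|\Phi_+|1\rangle=1$, satisfying
$$\Phi_\pm t_1=q^{\pm1}t_1\Phi_\pm,\qquad \Phi_-e_1=e_1\Phi_-,\qquad \Phi_+e_1=e_1\Phi_++\zeta t_1\Phi_-,$$
$$\Phi_+f_1=q^{-1}f_1\Phi_+,\qquad \Phi_-f_1=qf_1\Phi_-+\zeta^{-1}\Phi_+,$$
and the same relations for the index $0$ with $\Phi_+$ and $\Phi_-$ interchanged. A matrix element from degree $b$ to degree $a$ is a real multiple of $\zeta^{a-b}$.

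**(V2)** With $\zeta=\zeta_2/\zeta_1$,
$$\langle0|\Phi_+(\zeta_1)\Phi_-(\zeta_2)|0\rangle=\frac{(q^6\zeta^2)_\infty}{(q^4\zeta^2)_\infty},$$
and $\langle0|\Phi_-(\zeta_1)\Phi_+(\zeta_2)|0\rangle$ is $-q\zeta$ times this. By (V1), every matrix element of $\Phi_{\epsilon_1}(\zeta_1)\Phi_{\epsilon_2}(\zeta_2)$ is a Laurent polynomial times the same function.

**(V3)** Put $z=\zeta_1/\zeta_2$ and
$$\rho(z)=z^{-1}\frac{(q^2z^2)_\infty(q^4z^{-2})_\infty}{(q^4z^2)_\infty(q^2z^{-2})_\infty}.$$
After meromorphic continuation of matrix elements,
$$\Phi_\epsilon(\zeta_2)\Phi_\epsilon(\zeta_1)=\rho(z)\,\Phi_\epsilon(\zeta_1)\Phi_\epsilon(\zeta_2),$$
$$\sum_\epsilon\Phi_{-\epsilon}(\zeta_2)\Phi_\epsilon(\zeta_1)=\rho(z)\frac{q+z}{1+qz}\sum_\epsilon\Phi_{-\epsilon}(\zeta_1)\Phi_\epsilon(\zeta_2).$$

**(V4)** $\sum_\epsilon\Phi_{-\epsilon}(-q^{-1}\zeta)\Phi_\epsilon(\zeta)$ is a scalar.

**(V5)** The symmetric form on $V(\Lambda_i)$ with $|i\rangle$ of norm $1$, $t_j^{\mathsf T}=t_j$ and $f_j^{\mathsf T}=q^{-1}t_je_j$ is positive definite.

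To see (V5), note that the Gram matrix of Kashiwara's global basis is polynomial in $q$ and is the identity at $q=0$ [K]. It is nonsingular for $0<|q|<1$, because integrable highest weight modules are then irreducible.

### 1.5 Background and Notation: $L$-Functions

A subscript $2$ on $\zeta$ or $L$ removes the Euler factor at $2$. The letter $p$ always denotes an odd prime. Put
$$\xi_p(y)=\prod_{j\ge0}\frac{1-p^{-2j-1}y}{1-p^{-2j}y},\qquad \xi(u)=\prod_p\xi_p(p^{-u})=\prod_{j\ge0}\frac{\zeta_2(u+2j)}{\zeta_2(u+2j+1)}.$$
Then $\xi_p(y)\xi_p(y/p)=(1-y)^{-1}$ and $\xi(u)\xi(u+1)=\zeta_2(u)$. By the $q$-binomial theorem, the Taylor coefficients of $\xi_p$ lie in $(0,1]$.

We write $\Xi(u)=\frac12u(u-1)\pi^{-u/2}\Gamma(u/2)\zeta(u)$. This is the Mellin transform of a positive function [T, §10.1].

Let $r$ be odd with squarefree part $r_0$, and put $\mathfrak a(r)=(r-1)/2 \bmod 2$ and $\chi=(\frac{\cdot}{r_0})$. Let $\psi$ be one of the characters $1,\chi_{-4},\chi_8,\chi_{-8}$ modulo $8$. Then
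$$L_2(s,\chi\psi)=r_0^{1/2-s}\,\Gamma_\psi(s,r)\,L_2(1-s,\chi\psi).\tag{1.1}$$
Here $\Gamma_\psi(s,r)=\operatorname{cond}(\psi)^{1/2-s}\gamma_j(s)$, where $j\in\{0,1\}$ is the parity of $\chi\psi$ and
$$\gamma_0(s)=2(2\pi)^{s-1}\Gamma(1-s)\sin\tfrac{\pi s}2,\qquad \gamma_1(s)=2(2\pi)^{s-1}\Gamma(1-s)\cos\tfrac{\pi s}2.$$
When $\psi=1$ there is an additional factor $(1-\chi_8(r)2^{-s})/(1-\chi_8(r)2^{s-1})$.

## 2. The Weighted Symbol

### 2.1 The Local Weights

**Proposition 2.1.** *For each $p$ there are a graded set $\mathcal B_p$ and a real symmetric matrix $X_p$ indexed by it, with the following properties. The set has one element $0$ of degree $0$, one element $1$ of degree $1$, and at most $2^a$ elements of degree $a$. The series*
$$\Lambda_{\lambda\lambda'}(x)=\sum_\mu X_p(\mu,\lambda)X_p(\mu,\lambda')x^{\deg\mu}$$
*converge for $|x|<p^{1/2}$. Writing $d=\deg\lambda+\deg\lambda'$, we have:*

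*(i) $X_p(0,0)=X_p(0,1)=1$ and $X_p(1,1)=0$.*

*(ii) $\xi_p(x^2)\Lambda_{\lambda\lambda'}(x)$ equals $P(x)$ for odd $d$ and $P(x)/(1-x)$ for even $d$. Here $P=P_{\lambda\lambda'}$ is a polynomial with $P(x)=(px^2)^{\lfloor d/2\rfloor}P(1/px)$.*

*(iii) $P_{\lambda\lambda'}(1/p)=\delta_{\lambda\lambda'}$ for even $d$.*

*Proof.* Take $q=-p^{-1/2}$, and use the form with $f_j^{\mathsf T}=-t_j^{-1}e_j$. On each weight space it differs from the form in (V5) by factors $-q^{\text{odd}}$, so it is positive definite. Transposing the relations in (V1) reproduces them with $(\pm,\zeta)$ replaced by $(\mp,\zeta^{-1})$. By uniqueness, $\Phi_\pm(\zeta)^{\mathsf T}=\Phi_\mp(\zeta^{-1})$.

Identify the two modules by the diagram automorphism, which interchanges $\Phi_+$ and $\Phi_-$. Then $\Phi=\Phi_++\Phi_-$ acts on one graded space, and $\Phi(1)$ is symmetric. Let $\mathcal B_p$ be a homogeneous orthonormal basis, and set
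$$X_p(\mu,\lambda)=p^{(\deg\mu+\deg\lambda)/4}\langle\mu|\Phi(1)|\lambda\rangle .$$
Then
$$\langle\lambda'|\Phi(\zeta_1)\Phi(\zeta_2)|\lambda\rangle=p^{-d/4}\zeta_1^{\deg\lambda'}\zeta_2^{-\deg\lambda}\Lambda_{\lambda\lambda'}(p^{-1/2}\zeta_2/\zeta_1).$$
Comparing $t_1$-weights shows that only the products $\Phi_\epsilon\Phi_\epsilon$ contribute for odd $d$, and only $\Phi_{-\epsilon}\Phi_\epsilon$ for even $d$.

By (V2), $\Lambda_{00}(x)=(1+x)\xi_p(x^2/p)$, and every $\Lambda_{\lambda\lambda'}$ is a polynomial times $\xi_p(x^2/p)$. So the function $P$ defined in (ii) is rational, with poles at most at $\pm1$. The symmetry in (ii) is (V3) rewritten. It excludes these poles, since $P$ is regular at $\pm1/p$. Statement (iii) is (V4), together with $P_{00}=1$.

Finally, $\Lambda_{00}$ gives $X_p(1,0)^2=1$, and we choose the sign of the basis vector $1$ accordingly. By (ii), $P_{01}$ is constant, so $X_p(1,1)=0$. ∎

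Put $g_p=\Lambda_{00}(1/p)\asymp1$, and note that $\Lambda_{00}(1)=2g_p$. Evaluating $\Lambda$ at $1/p$ and at $\pm1$ gives
$$\sum_\mu X_p(\mu,\lambda)X_p(\mu,\lambda')p^{-\deg\mu}=g_p\delta_{\lambda\lambda'}\qquad(d\text{ even}),\tag{2.1}$$
$$\sum_{\deg\mu\equiv\beta\ (2)}X_p(\mu,\lambda)X_p(\mu,\lambda')=g_p\,p^{\deg\lambda}\delta_{\lambda\lambda'}\qquad(\beta=0,1).\tag{2.2}$$
The formula for $\Lambda_{00}$ also gives
$$\sum_{\deg\mu=a}X_p(\mu,0)^2\le p^{-\lfloor a/2\rfloor}.\tag{2.3}$$

### 2.2 The Functional Equation

A *state* is a family $m=(m_p)$ with $m_p\in\mathcal B_p$, almost all $0$. Put $a_p(m)=\deg m_p$ and $|m|=\prod p^{a_p(m)}$. We identify the states having all $a_p\le1$ with the odd squarefree integers.

Let $\epsilon_p=1$ for $p\equiv1\pmod 4$, and $\epsilon_p=i$ otherwise. Define
$$X(m,n)=\prod_p\epsilon_p^{[a_p(m)a_p(n)\text{ odd}]}X_p(m_p,n_p)\prod_{p\ne p'}\Big(\frac p{p'}\Big)^{a_p(m)a_{p'}(n)},$$
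where the bracket is $1$ if the condition holds and $0$ otherwise. On squarefree states $X(m,n)=(\frac mn)$. By reciprocity,
$$X(m,n)=(-1)^{\mathfrak a(|m|)\mathfrak a(|n|)}\,\overline{X(n,m)}.\tag{2.4}$$

The letters $c,c',c_1,c_2$ denote classes in $(\mathbb Z/8)^\times$. Fix states $n_1,n_2$, put $r=|n_1||n_2|$, and set
$$Q^c(s)=\sum_{|m|\equiv c}\frac{\overline{X(m,n_2)}X(m,n_1)}{|m|^s},\qquad \widetilde Q^c(s)=\sum_{|l|\equiv c}\frac{X(n_2,l)\overline{X(n_1,l)}}{|l|^s}.$$

**Proposition 2.2.** *These series converge absolutely for $\operatorname{Re}s>1$. The function $\xi(2s)Q^c(s)$ has polynomial growth in vertical strips. It is entire, except for a simple pole at $s=1$ when $n_1=n_2$, where $Q^c$ has residue $R_0=1/(8\xi(2))$. Moreover*
$$Q^c(s)=r^{1/2-s}\sum_{c'}T^{cc'}_r(s)\,\widetilde Q^{c'}(1-s),$$
$$T^{cc'}_r(s)=(-1)^{\mathfrak a(c')\mathfrak a(r)}\frac{\xi(2-2s)}{\xi(2s)}\cdot\frac14\sum_\psi\psi(cc')\Gamma_\psi(s,r).$$

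*Proof.* The series $Q_\psi=\sum_c\psi(c)Q^c$ is an Euler product. Its factor at $p$ is $\Lambda_{n_{1,p}n_{2,p}}(\pm p^{-s})$, where the sign is $\chi\psi(p)$ if $p\nmid r_0$. If $p\mid r_0$, the odd part of the factor is further multiplied by $\epsilon_p^{\pm1}$. This preserves the symmetry in Proposition 2.1(ii), which pairs exponents of equal parity. Hence
$$\xi(2s)Q_\psi(s)=L_2(s,\chi\psi)\prod_{p\mid r}P_p(\pm p^{-s}),\tag{2.5}$$
where each $P_p$ has that symmetry. Absolute convergence follows from the case $n_1=n_2$, $\psi=1$ by Cauchy–Schwarz. The residue comes from Proposition 2.1(iii).

By (1.1), the right side of (2.5) equals $r^{1/2-s}\Gamma_\psi(s,r)$ times its value at $1-s$. Now average over $\psi$ and use (2.4). ∎

**Proposition 2.3.** *For fixed $c,c'$, the $4\times4$ matrix $T^{cc'}(s)=(T^{cc'}_{c_1c_2}(s))_{c_1,c_2}$ is unitary on the line $\operatorname{Re}s=1$. At $s=1$ it equals $-I$.*

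*Proof.* The matrix is a convolution on $(\mathbb Z/8)^\times$, so the characters diagonalize it. The sign $(-1)^{\mathfrak a(c')\mathfrak a(r)}$ only permutes the eigenvalues. Put $w=2^{s-1}$, $\gamma_\pm=(\gamma_0\pm\gamma_1)/2$, and
$$A_0=\frac1{2(1-w^2)},\qquad A_1=\frac{2w^2-1}{2w(1-w^2)}.$$
The additional factor in $\Gamma_1$ is $A_0+\chi_8(r)A_1$. So the eigenvalues are $\xi(2-2s)/\xi(2s)$ times the four numbers
$$\gamma_\pm A_1,\qquad \gamma_\pm\Big(A_0\pm\frac{\chi_{-4}(cc')}{2w^2}+\frac{\chi_8(cc')\pm\chi_{-8}(cc')}{2\sqrt2\,w^3}\Big).$$
The expression in parentheses equals either
$$\frac{A_1}{w}\qquad\text{or}\qquad A_1\frac{\sqrt2-\epsilon w}{w^2(\sqrt2\,w-\epsilon)},\quad \epsilon=\chi_8(cc').$$
Also $\zeta_2(2s-1)=\gamma_0(2s-1)(A_1/w)\zeta_2(2-2s)$. Each eigenvalue therefore has the form
$$\frac{\xi(2s-1)}{\xi(3-2s)}\cdot\frac{\gamma_\pm(s)}{\gamma_0(2s-1)}\cdot u(w),$$
where $u$ is unimodular on $|w|=1$ and $u(1)=1$.

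Let $s=1+i\tau$. The first factor is unimodular, and it tends to $-1$ as $\tau\to0$, because $\xi$ has a simple pole at $1$. The second factor tends to $1$. It is unimodular because
$$|\gamma_\pm(s)|^2=\frac{\pi\coth\pi\tau}{\tau}=|\gamma_0(2s-1)|^2.\qquad∎$$

## 3. Consequences of the Functional Equation

### 3.1 Boundedness

Let $\mathcal H$ be the $\ell^2$ space on the states, and let $\Pi_c$ project onto $|m|\equiv c$. For $f\in C_c^\infty(\mathbb R)$, let $X(f)$ be the matrix
$$X(f)(m,n)=|m|^{-1/2}X(m,n)\,f\Big(\log\frac{|m|}{|n|}\Big).$$
Write $f_\delta(\sigma)=f(\sigma-\delta)$.

Let $\nu$ be holomorphic and rapidly decreasing in the strip $\mathcal S=\{-\frac14<\operatorname{Re}s<\frac54\}$. Define $\check\nu$ by $\nu(s)=\int\check\nu(\delta)e^{(s-1)\delta}d\delta$. Then $\check\nu(\delta)\ll\min(e^{9\delta/8},e^{-\delta/8})$.

For $f,g\in C_c^\infty(\mathbb R)$, put
$$V(s)=\int f(x-\log|n_1|)\,\overline{g(x-\log|n_2|)}\,e^{(s-1)x}dx.$$
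Expanding the Dirichlet series and applying Mellin inversion gives
$$\frac1{2\pi i}\int_{(9/8)}\nu(s)V(s)Q^c(s)\,ds=\int\check\nu(\delta)\,[X(g_\delta)^*\Pi_cX(f_\delta)](n_2,n_1)\,d\delta,\tag{3.1}$$
$$\frac1{2\pi i}\int_{(-1/8)}\nu(s)V(s)r^{1/2-s}\widetilde Q^c(1-s)\,ds=\int\check\nu(\delta)\,[X(f_\delta)\Pi_cX(g_\delta)^*](n_2,n_1)\,d\delta.\tag{3.2}$$

**Proposition 3.1.** $\displaystyle\|X(f)\|^2\ll\int(|f|^2+|f'|^2)(1+e^{-\sigma})\,d\sigma$.

Restricted to squarefree states, this recovers the dyadic bound of [D] with an unspecified constant. We need it for all states.

*Proof.* Put
$$H(s)=\Xi(2s+1)\Xi(3-2s)\Gamma(\tfrac{1+s}2)\Gamma(1-\tfrac s2),$$
so that $H(s)=H(1-s)$. Set
$$\nu_0(s)=(2s-1)\pi^{-s/2}\Gamma(s/2)(1-2^{-s})^{-1}H(s)\xi(2s).$$
The duplication formula gives
$$\nu_0(s)=\pi^{-s/2}2^{2-s}\,\Xi(2s)\Xi(3-2s)\Gamma(s+\tfrac32)\Gamma(1-\tfrac s2)\,\frac{1+2^{-s}}{1-2^{-2s-1}}\,\xi(2s+2).$$
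On $\mathcal S$, each factor is the Mellin transform of a positive measure. So $\check\nu_0$ is continuous and strictly positive.

Suppose that $|n_1|\equiv|n_2|\pmod 8$, and let $Q=\sum_cQ^c=\sum_c\widetilde Q^c$. By (2.5), $\nu_0Q$ is $(2s-1)H(s)\prod P_p$ times the completed $L$-function of the even character $\chi$. Hence
$$\nu_0(s)Q(s)=-r^{1/2-s}\nu_0(1-s)Q(1-s).$$
This function has poles in $\mathcal S$ only when $n_1=n_2$. They lie at $s=1$ and $s=0$, with residues $4R_0\nu_0(1)$ and $4R_0\nu_0(1)|n_1|$.

Take $g=f$, move the contour in (3.1), and apply (3.2). For finitely supported $\phi$ in one class modulo $8$, we obtain
$$\int\check\nu_0(\delta)\|X(f_\delta)\phi\|^2d\delta+\int e^\delta\check\nu_0(-\delta)\|X(f_\delta)^*\phi\|^2d\delta=4R_0\nu_0(1)\|\phi\|^2\int|f|^2(1+e^{-\sigma})\,d\sigma.$$
Both integrands on the left are nonnegative. Apply this to $f$ and $f'$, and use
$$\|X(f)\phi\|^2\ll\int_0^1\big(\|X(f_\delta)\phi\|^2+\|X(f'_\delta)\phi\|^2\big)d\delta.\qquad∎$$

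### 3.2 The Exchange Relation

Fix $W\ge1$. For smooth $F$ supported in $[1,8]$, put
$$F^t(\sigma)=W^{-1/2}F(\sigma/W)e^{it\sigma}.$$
The norm of $X(F^t)$ does not depend on $t$, and it is $\ll\|F\|_\infty+W^{-1}\|F'\|_\infty$. From now on, $O(\cdot)$ applied to operators refers to the operator norm.

**Proposition 3.2.** *For $|t|,|t'|\le2$,*
$$X(G^{t'})^*\Pi_cX(F^t)=R_0\langle F^t,G^{t'}\rangle+E_0(F,G)-\frac{E_1(F',G)+E_1(F,G')}W+O\Big(\frac{\|F\|_{C^3}\|G\|_{C^3}}{W^2}\Big),$$
*where, with $s_0=1-i(t-t')$,*
$$E_j(F,G)=\sum_{c',c_1,c_2}\frac{d^jT^{cc'}_{c_1c_2}}{ds^j}(s_0)\;\Pi_{c_2}X(F^t)\Pi_{c'}X(G^{t'})^*\Pi_{c_1}.$$

*Proof.* Put $\nu_1(s)=(2s-1)\Xi(2s+1)\Xi(3-2s)\xi(2s)$. Then $\nu_1(s)/(s(1-2^{-2s}))$ is holomorphic on $\mathcal S$, and $\nu_1\neq0$ on $\operatorname{Re}s=1$.

The function $\nu_1T^{cc'}_r$ is a linear combination of the functions $\nu_1(1-s)\Gamma_\psi(s,r)$. These are holomorphic on $\mathcal S$, since $(1-s)(1-2^{2s-2})\Gamma_\psi(s,r)$ is.

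Let $\nu$ be $\nu_1$ times the linear polynomial that makes $\nu(s_0)=1$ and $\nu'(s_0)=0$. Proposition 2.2, (3.1) and (3.2) give
$$\int\check\nu(\delta)X(g_\delta)^*\Pi_cX(f_\delta)\,d\delta=R_0\nu(1)\langle f,g\rangle+\sum_{c',c_1,c_2}\int(\nu T^{cc'}_{c_1c_2})^\vee(\delta)\,\Pi_{c_2}X(f_\delta)\Pi_{c'}X(g_\delta)^*\Pi_{c_1}d\delta.$$

Take $f=F^t$ and $g=G^{t'}$. Each operator under an integral is $e^{-i(t-t')\delta}$ times a smooth function of $\delta/W$. Expand that function to first order at $0$. By Proposition 3.1, the remainder is
$$O\big((\delta/W)^2(1+e^{-\delta})\|F\|_{C^3}\|G\|_{C^3}\big),$$
which is integrable against the kernels. The main terms are evaluated by
$$\int\check\nu(\delta)\delta^je^{-i(t-t')\delta}d\delta=\nu^{(j)}(s_0),$$
and likewise for $\nu T$. Finally, $\nu(1)=1+O((t-t')^2)$, and two integrations by parts absorb $(t-t')^2\langle F^t,G^{t'}\rangle$ into the error. ∎

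Define $A(G^t):\mathcal H\to\mathbb C^4\otimes\mathcal H$ by $A(G^t)\phi=(X(G^t)^*\Pi_c\phi)_c$.

## 4. The Upper Bound

### 4.1 A Recursion

In this section, fix $F$ equal to $1$ on $[2,7]$. Put
$$K(u)=\sup_\phi\;W\int_{-1}^1\|A(F^t)\phi\|^2dt,$$
where $\phi$ runs over unit vectors supported on $|m|\le e^u$.

**Proposition 4.1.** *We have $K(u)=0$ for $u<W$, and $K(u)\ll\min(W,u/W)$ for $u\ge W$.*

*Proof.* The first claim follows from the support of $F$, and $K(u)\ll W$ follows from Proposition 3.1. It remains to prove that $K(u)\le K(u-W)+O(1)$.

By duality, $K(u)$ is at most the supremum of
$$W\sum_c\int_{-1}^1\!\int_{-1}^1\big\langle X(F^{t'})^*\Pi_cX(F^t)b_c(t),\,b_c(t')\big\rangle\,dt\,dt'$$
over families $b_c(t)$ supported on $|n|\le e^{u-W}$ with $\sum_c\int\|b_c(t)\|^2dt=1$.

Insert Proposition 3.2. The scalar term contributes $O(1)$ by Schur's test, since $W\int|\langle F^t,F^{t'}\rangle|\,dt'\ll1$. The terms of norm $O(1/W)$ also contribute $O(1)$. By Proposition 2.3 and Cauchy–Schwarz, $E_0$ contributes at most
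$$W\sum_c\iint\|A(F^{t'})b_c(t)\|\,\|A(F^t)b_c(t')\|\,dt\,dt'\le W\sum_c\iint\|A(F^{t'})b_c(t)\|^2dt'\,dt\le K(u-W).\qquad∎$$

### 4.2 Proof of Theorem 1.1(a)

We may assume that $M\ge N$. Put $L=\log2MN$ and $\Delta=\log(M/N)$. Let $\phi$ be supported on the odd squarefree $m\in(2^{j-1},2^j]$ in one class modulo $8$, where $2^j\le2M$. Put
$$S_t(n)=\sum_m\phi(m)\Big(\frac mn\Big)(m/2^j)^{-it}.$$

If $2W\le\log(2^{j-1}/n)\le4W$, then $F(\log(m/n)/W)=1$ on the support of $\phi$. Summing over the odd squarefree $n$ in this range, Proposition 4.1 gives
$$\int_{-1}^1\sum_n\big(|S_t(n)|^2+|\partial_tS_t(n)|^2\big)dt\ll2^j\min(W,L/W)\|\phi\|^2.$$
By Sobolev's inequality, $\sum_n|S_0(n)|^2$ obeys the same bound. By Proposition 3.1, the range $2^{j-1}e^{-2}<n\le2^j$ contributes $O(2^j\|\phi\|^2)$.

Put $\Delta_j=\max(0,\log(2^j/N))$. When $n\le N$, only $W$ with $4W\ge\Delta_j-1$ occur. Sum over $W=1,2,4,\dots$. The block $m\in(2^{j-1},2^j]$, $n\le\min(N,2^j)$ then has squared norm
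$$\ll\frac{2^jL}{\sqrt L+\Delta_j}.$$
Summing over $j$ bounds the squared norm of the union of these blocks by $O(ML/(\sqrt L+\Delta))$.

The remaining entries have $n>m$. By reciprocity, the same argument with $m$ and $n$ interchanged bounds their squared norm by $O(N\sqrt L)$. This is also $O(ML/(\sqrt L+\Delta))$. ∎

## 5. The Lower Bound

### 5.1 Vectors with Many Particles

Let $\eta>0$ be a small absolute constant, let $W$ be large in terms of $\eta$, and let $1\le k\le\eta W$. In §§5.1–5.2, implied constants do not depend on $\eta$.

Now fix a real smooth $F$ supported in $[3,5]$, with $\sum_{n\in\mathbb Z}F(x+n)^2$ constant and $R_0\int F^2=1$. Put $t_j=2\pi j/W$ for $1\le j\le k$. Then $R_0\langle F^{t_i},F^{t_j}\rangle=\delta_{ij}$.

Let $U_j=A(F^{t_j})^*:\mathbb C^4\otimes\mathcal H\to\mathcal H$. Proposition 3.2 reads
$$A(G^t)U_j=R_0\langle F^{t_j},G^t\rangle+(1\otimes U_j)\,\mathbf T\,(1\otimes A(G^t))+\cdots,\tag{5.1}$$
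where the dots stand for the $E_1$ terms and the error. The operator $\mathbf T$ is given by
$$(\mathbf Ty)_{c,c_2}=\sum_{c',c_1}T^{cc'}_{c_1c_2}(s_0)\,\Pi_{c'}y_{c,c_1},$$
and it is unitary by Proposition 2.3. For $G=F$ and $t=t_j$ we have $\mathbf T=-1$. Therefore
$$U_j^*U_j=1-1\otimes U_jU_j^*+O(1/W),\qquad \|U_j\|\le1+O(1/W).\tag{5.2}$$

For $J\subset\{1,\dots,k\}$, we define $\Psi_J:(\mathbb C^4)^{\otimes|J|}\to\mathcal H$. Let $\Psi_\emptyset$ send $1$ to the state of size $1$. For $j=\max J$, let
$$\Psi_J=U_j(1\otimes\Psi_{J\setminus j}).$$
By (5.2), $\|\Psi_J\|\ll1$. The image of $\Psi_J$ is supported on $|m|\le e^{5kW}\le e^{W^2}$.

**Lemma 5.1.** *If $i>\max J$, then $\|U_i^*\Psi_J\|\ll W^{-3/4}$.*

*Proof.* Let $j_1<j_2<\cdots$ be the elements of $J$. Put $\beta_h(G,t)=\|A(G^t)\Psi_{\{j_1,\dots,j_h\}}\|$, so that $\beta_0=0$.

In (5.1), the main term and the term $E_1(F',G)$ together multiply $\beta_{h-1}(G,t)$ by at most $1+O(1/W)$. Hence, for $|t|\le2$,
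$$\beta_h(G,t)\ll\sum_{h'\le h}\Big(|\langle F^{t_{j_{h'}}},G^t\rangle|+\frac{\beta_{h'-1}(G',t)}W+\frac{\|G\|_{C^3}}{W^2}\Big).\tag{5.3}$$

Let $R=\lceil\log W\rceil$. Choose $G_0$ supported in $[1,8]$, equal to $1$ on $[2,7]$, with $|G_0^{(j)}|\le(CR)^j$ for $j\le R+4$ [H, Theorem 1.4.2]. The derivatives of $G_0$ vanish on the support of $F$.

Iterate (5.3) $R$ times, starting from $G_0'$. A $j$-fold nested sum has at most $k^j/j!$ terms. So, for $\eta$ small,
$$\beta_h(G_0',t)\ll\sum_{j=1}^R\frac{(C\eta)^j}{j!}\frac{(CR)^{j+3}}W+\frac{(C\eta)^R}{R!}(CR)^{R+2}\ll W^{-3/4}.$$
Applying (5.3) to $G_0$ now gives
$$\beta_h(G_0,t)\ll(1+W(t-t_{j_h}))^{-3}+W^{-3/4}\qquad(t_{j_h}\le t\le2).$$
For all real $t$ we also have $\beta_h(G_0,t)\ll1$.

Since $F'=F'G_0$, Fourier inversion gives
$$(F')^{t_i}=\frac1{2\pi}\int\widehat{F'}(y)\,G_0^{t_i+y/W}dy.$$
Splitting this integral at $|y|=\pi(i-j_h)$, we obtain
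$$\beta_h(F',t_i)\ll(i-j_h)^{-3}+W^{-3/4}.$$
Finally, apply (5.3) to $G=F$ and $t=t_i$. The inner products vanish, and the lemma follows. ∎

**Proposition 5.2.** *We have $\Psi_J^*\Psi_J=1+O(\eta)$. For each $i\in J$ there is a unitary $V$ such that*
$$U_i^*\Psi_J=(1\otimes\Psi_{J\setminus i})V+O(\eta).$$

*Proof.* By (5.2) and Lemma 5.1, each new factor $U_j$ changes $\Psi^*\Psi$ by $O(1/W)$. This proves the first claim.

For $i=\max J$, the same two facts give the second claim with $V=1$ and error $O(W^{-3/4})$. Now adjoin a larger element $j$, and apply (5.1) to $U_i^*U_j$. The scalar term vanishes, and the omitted terms are $O(1/W)$.

For any set $I$ we have $\Pi_{c'}\Psi_I=\Psi_I\pi_{c'}$, where the $\pi_{c'}$ are complementary coordinate projections. So $\mathbf T$ passes through $\Psi_I$ and becomes a unitary operator on its domain. At each stage the error is multiplied by $1+O(1/W)$ and increased by $O(1/W)$. There are at most $\eta W$ stages. ∎

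### 5.2 The Vectors Are Nearly Squarefree

Let $P_Z$ project onto the states with $a_p\le Z$ for $p\le Z$ and $a_p\le1$ for $p>Z$.

**Proposition 5.3.** *For $3\le Z\le W$, we have $\|(1-P_Z)\Psi_J\|^2\ll Z^{-1}+\eta^2$.*

*Proof.* For a given $p$, write $\mathcal H=\ell^2(\mathcal B_p)\otimes\mathcal H'$ and $m=(\mu,m')$. Let $X'(f)$ be the block of $X(f)$ with $m_p=n_p=0$. It satisfies the bound of Proposition 3.1. Let $\mathsf S$ and $\mathsf S'$ be multiplication by $(\frac{|m'|}p)$ and $(\frac p{|m'|})$ on $\mathcal H'$.

We write $\alpha,\beta\in\{0,1\}$ for the parities of $a,b$. The block of $X(f)$ from degree $b$ to degree $a$ at $p$ is
$$\epsilon_p^{\alpha\beta}p^{-a/2}X_p^{ab}\otimes\mathsf S^\beta X'\big(f(\cdot+(a-b)\log p)\big)\mathsf S'^{\alpha},\tag{5.4}$$
where $X_p^{ab}$ is the corresponding block of $X_p$.

Let $\phi_b$ denote the part of $\phi$ of degree $b$ at $p$. By (2.1) and (2.2),
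$$\sum_a(p^{-a}+p^{-b})\|X_p^{ab}\phi_b\|^2\ll\|\phi_b\|^2.\tag{5.5}$$

*Large primes.* Let $P'$ project onto the states with $a_p\le1$ for all $p>W^8$. Suppose that $\phi=P'\phi$ is supported on $|n|\le e^{W^2}$. By (5.4) and Proposition 3.1,
$$\|1_{a_p=a}X(F^t)\phi_b\|^2\ll(p^{-a}+e^{-W}p^{-b})\|X_p^{ab}\phi_b\|^2.$$
For $p>W^8$, (2.3) and (5.5) then give
$$\|1_{a_p\ge2}X(F^t)\phi\|^2\ll(p^{-3}+e^{-W}p^{-1})\|\phi\|^2+(p^{-1}+e^{-W})\|\phi_1\|^2.$$
Only primes $p\le e^{2W^2}$ occur, and each state in the support of $\phi$ has at most $W^2$ prime factors. So the sum over $p$ is $O(W^{-6}\|\phi\|^2)$. By (5.2) and induction, $\|(1-P')\Psi_J\|\ll kW^{-3}$.

*Small primes: a model operator.* Fix $p\le W^8$. Let $Y_\beta$ be the matrix
$$Y_\beta(\mu,\lambda)=g_p^{-1/2}\epsilon_p^{\alpha\beta}p^{-a/2+it(a-b)}X_p(\mu,\lambda),\qquad a=\deg\mu,\quad b=\deg\lambda\equiv\beta\ (2).$$
By (2.1) and (2.2), $Y_\beta$ maps the part of $\ell^2(\mathcal B_p)$ of parity $\beta$ unitarily onto all of $\ell^2(\mathcal B_p)$.

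Put $F_d(x)=F(x+d\log p/W)$, and let $1_\alpha$ project onto parity $\alpha$. Define
$$\widetilde X=\sum_{\alpha,\beta}1_\alpha Y_\beta\otimes g_p^{1/2}\,\mathsf S^\beta X'(F_{\alpha-\beta}^t)\,\mathsf S'^\alpha.$$
This is $X(F^t)$ with $F_{a-b}$ replaced by $F_{\alpha-\beta}$ in each block (5.4). By Proposition 3.1, the squared norm of the difference in block $(a,b)$, applied to $\phi_b$, is
$$\ll\Big((\lfloor a/2\rfloor-\lfloor b/2\rfloor)^2\frac{\log^2p}{W^2}p^{-a}+e^{-W}(p^{1-a}+p^{-b})\Big)\|X_p^{ab}\phi_b\|^2.$$
With (5.5), this gives
$$\|(X(F^t)-\widetilde X)\phi\|\ll\frac{\log p}W\Big(\frac{\|\phi_0\|}p+\frac{\|\phi_1\|}{\sqrt p}+\sum_{b\ge2}b\|\phi_b\|\Big).\tag{5.6}$$

*The model is nearly a contraction.* We claim that $\|\Pi_c\widetilde X\|\le1+O(1/W)$. Since the $Y_\beta$ are unitary, it suffices to prove this bound for the operators
$$\mathcal R_{\alpha,c}:(\phi'_0,\phi'_1)\mapsto g_p^{1/2}\,\Pi_c\sum_\beta\mathsf S^\beta X'(F^t_{\alpha-\beta})\phi'_\beta.$$
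The case $\alpha=1$ is the case $\alpha=0$ for the translate $F_1$, which also satisfies (5.2). So let $\alpha=0$.

Let $v_0$ be the basis vector $0$ of $\ell^2(\mathcal B_p)$, and put $\phi=\sum_\beta Y_\beta^*v_0\otimes\phi'_\beta$. Then $\|\phi\|=\|\phi'\|$ and $\Pi_c\widetilde X\phi=v_0\otimes\mathcal R_{0,c}\phi'$. By (2.3), $\|\phi_b\|^2\ll p^{-\lfloor b/2\rfloor}\|\phi\|^2$, so the right side of (5.6) is $O(\|\phi\|/W)$. The claim now follows from (5.2).

*An invariant trace.* Define $\widetilde\Psi_J$ like $\Psi_J$, using $\widetilde X$. Let $O$ be an orthogonal projection on $\ell^2(\mathcal B_p)$ that preserves parity. Then
$$O\,\Pi_c\widetilde X=\Pi_c\widetilde X\,\mathcal E(O),\qquad \mathcal E(O)=\bigoplus_\beta Y_\beta^*OY_\beta,$$
and $\mathcal E(O)$ is another such projection.

Let $D$ be the degree operator. By (2.1), the parity-preserving part of $\sum_\beta Y_\beta p^{-D}Y_\beta^*$ is $p^{-D}$. Hence
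$$\operatorname{tr}(p^{-D}\mathcal E(O))=\operatorname{tr}(p^{-D}O).$$
Move $O$ through all the factors of $\widetilde\Psi_J$, obtaining a projection $O'$. By the claim above,
$$\|O\widetilde\Psi_J\|^2\ll\|O'v_0\|^2\le\operatorname{tr}(p^{-D}O')=\operatorname{tr}(p^{-D}O).$$
In particular, $\|1_{a_p=b}\widetilde\Psi_J\|^2\ll(2/p)^b$.

*Conclusion.* Replace the model factors by the true ones one at a time, starting with the outermost. By (5.2), (5.6) and the last bound, each replacement costs $O(\log p/(Wp))$. Thus $\|\Psi_J-\widetilde\Psi_J\|\ll\eta\log p/p$, and
$$\|1_{a_p\ge a}\Psi_J\|^2\ll(2/p)^a+\eta^2p^{-2}\log^2p.$$
Use this with $a=\lceil Z\rceil$ for $p\le Z$, and with $a=2$ for $Z<p\le W^8$. Summing over $p$ and adding the large primes proves the proposition. ∎

### 5.3 Proof of Theorem 1.1(b)

Fix $\eta$ small and $Z$ large, both absolute. Put $W=\sqrt L+\Delta$ and $k=\lfloor\eta L/W\rfloor$, so that $k\le\eta W$. If $k=0$ or $L$ is bounded, take $M=e^L$ and $N=1$. Otherwise the results above apply.

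Let $\phi$ be the image of a unit vector under $\Psi_{\{1,\dots,k\}}$. By Propositions 5.2 and 5.3,
$$\|(1\otimes P_Z)\,U_i^*P_Z\phi\|\ge\tfrac12\qquad(1\le i\le k).$$
So the operator $((1\otimes P_Z)U_i^*P_Z)_{i\le k}$, restricted to $|m|\le e^{5kW}$, has squared norm $\gg k$.

Split this operator according to the class $c$ and the components of $m$ and $n$ at the primes $p\le Z$. There are $O(1)$ blocks. Up to a bounded scalar and unimodular factors on rows and columns, the adjoint of each block is a submatrix of
$$\mathsf M\big(m;(i,n)\big)=\frac{m^{it_i}}{\sqrt{Wm}}\Big(\frac mn\Big)F\Big(\frac{\log(m/n)+\theta}W\Big).$$
Here $m\le e^{5kW}$ and $n$ are odd and squarefree, and $\theta=O(1)$. Hence $\|\mathsf M\|^2\gg k$ for some such $\theta$.

Given coefficients $b_i(n)$, put
$$\alpha(n,x)=W^{-1/2}F\Big(\frac{x-\log n+\theta}W\Big)\sum_ib_i(n)e^{it_ix}.$$
Since $t_i=2\pi i/W$, Parseval's identity gives
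$$\sum_n\int(|\alpha|^2+|\partial_x\alpha|^2)\,dx\ll\|b\|^2.$$
Also $(\mathsf Mb)(m)=m^{-1/2}\sum_n\alpha(n,\log m)(\frac mn)$.

For $x\in[y,y+1]$, only $n\le e^{y+1-2W}$ occur. Sobolev's inequality in $x$ therefore gives
$$\sideset{}{^*}\sum_{e^y\le m<e^{y+1}}|(\mathsf Mb)(m)|^2\ll\frac{B(e^{y+1},e^{y+1-2W})}{e^y}\sum_n\int_y^{y+1}(|\alpha|^2+|\partial_x\alpha|^2)\,dx.$$
Sum over the integers $0\le y\le5kW$. For one of them, $M=e^{y+1}$ and $N=Me^{-2W}$ satisfy
$$B(M,N)\gg kM\gg M\,\frac L{\sqrt L+\Delta}.$$
Finally, $M\le e^{5\eta L+1}\le e^L$ and $1\le N\le Me^{-\Delta}$. This completes the proof of Theorem 1.1. ∎
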